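# Asymptotic Continuity of Distillable Entanglement and Its Failure for Distillable Key

Claude

*Autonomous unpublished manuscript*

## Abstract

Distillation with unlimited two-way classical communication is studied when the source state undergoes a small but *arbitrary* perturbation. It is proved that two bipartite states at trace distance $\varepsilon$ can be converted into each other, asymptotically and copy for copy, with at most $7\sqrt{\varepsilon}\log(6d/\varepsilon)$ ebits per copy, where $d$ is the smaller local dimension. Their distillable entanglements therefore differ by at most this amount. Hence the distillable entanglement is continuous at *every* state and is *asymptotically continuous*. For the distillable key, the opposite answer is obtained. There are states of $N$ qubits per party, at trace distance $O(1/N)$, whose key rates differ by a constant fraction of $N$. Both proofs use artificial noise. The second also uses a random code that is certified against a continuum of observations by quantization, as in the work of He and Yener on arbitrarily varying eavesdroppers.

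## I. INTRODUCTION

Entanglement distillation was introduced by Bennett et al. [1], [2], who showed that two parties can turn many copies of a noisy state into nearly perfect ebits by local operations and classical communication (LOCC). The best rate is the distillable entanglement $E_D$. The corresponding rate for secret key is the distillable key $K_D$ [3], [4], which can be positive even when $E_D$ is zero [4].

Both rates are defined for an exactly specified state, whereas a physical source is only ever known approximately. The standard way to express that a quantity tolerates such errors is *asymptotic continuity*: its value per qubit should be uniformly continuous in the state, independently of the dimension. This property has been proved for the entanglement of formation [5], the relative entropy of entanglement [6], the squashed entanglement [7] and the entanglement cost [8]. For $E_D$ and $K_D$ it has been a standing question; see, e.g., [9, Table 1].

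To our knowledge, the best previous result is that of Vidal [10]. It gives continuity of $E_D$ at distillable states in the interior of the state space, with a modulus that depends on the state. The difficulty is that an optimal protocol may act jointly on unboundedly many copies over unboundedly many rounds. Nothing in its definition prevents one undetected faulty copy from ruining the whole output.

A related robustness problem was solved by He and Yener [12], who sought one wiretap code for a continuum of eavesdropper channels. They add *artificial noise*, which makes the outputs of neighboring channels comparable. They then quantize the continuum and show by concentration that one random code serves every point of the quantized set. We apply the second device to distillation, and the first has an analogue in our proofs.

Our first contribution is that $E_D$ is asymptotically continuous. A little artificial noise turns two nearby states into the *same* state. The new step is to show that this noise can also be *removed* at a small entanglement cost, although neither party knows which copies it hit. The removal uses a distributed form of Grover's search [13], [14]. No property of the distillation protocol is needed.

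Our second contribution is that $K_D$ is not asymptotically continuous. We construct a source whose key is protected by a lock that a constant number of ebits can open, and which itself yields no ebits. Here the artificial noise and the quantization argument serve the converse.

Section II defines the rates, and Section III states the theorems. Section IV treats entanglement and Section V treats key. Section VI explains the difference between the two and compares our methods with earlier ones. Section VII closes with what remains unsettled.

## II. SYSTEM MODELS

Alice and Bob share $n$ copies of a state on finite-dimensional systems $A$ and $B$. We put $d=\min\{\dim A,\dim B\}\ge2$. Protocols have finitely many rounds and finite message alphabets, with no bound on either. Logarithms are to base 2, and distance means trace distance $\frac12\|\cdot\|_1$.

### A. Entanglement Distillation

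Let $\Phi_k$ be the maximally entangled state of Schmidt rank $k$. An ebit is $\Phi_2$. A rate $r$ is achievable for $\rho$ if LOCC maps take $\rho^{\otimes n}$ to within distance $o(1)$ of $\lfloor rn\rfloor$ ebits. The supremum of such rates is $E_D(\rho)$.

### B. Key Distillation

An eavesdropper holds a purification of $\rho^{\otimes n}$ and hears the transcript $Z$. Alice and Bob output $K_A,K_B$ in a set $\mathcal K$. The final state must be within distance $o(1)$ of one in which the keys are equal, uniform and independent of the eavesdropper. The supremum of the achievable rates $\frac1n\log|\mathcal K|$ is $K_D(\rho)$ [4], [16]. It is an LOCC monotone, and $E_D\le K_D\le\log d$.

### C. Conversion and Continuity

We write $\sigma\xrightarrow{c}\rho$ if, for every $c'>c$, LOCC maps take $\sigma^{\otimes n}$ and $\lceil c'n\rceil$ ebits to within distance $o(1)$ of $\rho^{\otimes n}$. Costs add when conversions are composed.

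A function $E$ is *asymptotically continuous* if there is a function $f$, with $f(\varepsilon)\to0$ as $\varepsilon\to0$, such that in all dimensions

$$\tfrac12\|\rho-\sigma\|_1\le\varepsilon\quad\Longrightarrow\quad|E(\rho)-E(\sigma)|\le f(\varepsilon)\log\dim(AB). \tag{1}$$

## III. MAIN RESULTS

For $0<\varepsilon\le1$, define

$$g(\varepsilon,d)=7\sqrt\varepsilon\,\log\frac{6d}{\varepsilon}. \tag{2}$$

*Theorem 1:* If $\frac12\|\rho-\sigma\|_1\le\varepsilon$, then $\sigma\xrightarrow{g(\varepsilon,d)}\rho$.

*Theorem 2:* If $\frac12\|\rho-\sigma\|_1\le\varepsilon$, then

$$|E_D(\rho)-E_D(\sigma)|\le g(\varepsilon,d). \tag{3}$$

In particular, $E_D$ is continuous at every state and is asymptotically continuous.

Theorem 1 also controls the key rate of a source that can supply its own ebits.

*Corollary 1:* If $\frac12\|\rho-\sigma\|_1\le\varepsilon$ and both states have positive $E_D$, then

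$$|K_D(\rho)-K_D(\sigma)|\le\frac{g(\varepsilon,d)\log d}{\min\{E_D(\rho),E_D(\sigma)\}}. \tag{4}$$

Hence $K_D$ is continuous at every distillable state.

These three statements are proved in Section IV. In Section V, we show that no bound of the form (1) holds for key.

*Theorem 3:* There are constants $c,C>0$ such that, for infinitely many $N$, there are states $\rho,\sigma$ of $N$ qubits per party with

$$\tfrac12\|\rho-\sigma\|_1\le\frac CN,\qquad K_D(\rho)-K_D(\sigma)\ge cN. \tag{5}$$

Thus $K_D$ is not asymptotically continuous.

*Remark 1:* Theorems 1 and 2 make no assumption on rank, support or distillability. The factor $\log d$ cannot be avoided. Mixing a product state with weight $\varepsilon$ of $\Phi_{d-1}$ on orthogonal local supports raises $E_D$ by at least $\varepsilon\log(d-1)$. □

## IV. THE DISTILLABLE ENTANGLEMENT

The proof has four steps:

1) Artificial noise turns $\sigma$ into a state $\omega$ that is also a noisy version of $\rho$ (Section IV-B).
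2) One joint reflection, which barely moves $\omega$, removes the noise (Section IV-C).
3) Any such reflection can be applied at a small entanglement cost (Section IV-D).
4) The ebits used are repaid from the distilled output (Section IV-E).

### A. Notation

We write $h$ for the binary entropy and use $h(x)\le x\log(e/x)$. Without loss of generality, $d=\dim A$. Any state of $AB$ can then be created at a cost of $\log d$ ebits per copy: Bob prepares it and teleports $A$.

We use Schumacher compression [17] in the following form. Given $n$ copies of a state $\xi_{CC''}$, the systems $C^n$ can be transmitted at any qubit rate above the entropy $S(\xi_C)$, with vanishing error in the joint state of $C^nC''^n$. By teleportation, each transmitted qubit costs one ebit.

### B. Artificial Noise

Let $\varepsilon_0\le\varepsilon$ be the distance between $\rho$ and $\sigma$, which we may assume positive. Write $\rho-\sigma=\varepsilon_0(\Delta_+-\Delta_-)$ with states $\Delta_\pm$. Put $p=\varepsilon_0/(1+\varepsilon_0)\le\varepsilon$. Then

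$$\omega:=(1-p)\sigma+p\Delta_+=(1-p)\rho+p\Delta_-. \tag{6}$$

*Lemma 1:* $\sigma\xrightarrow{p\log d}\omega$.

*Proof:* The parties select each copy independently with probability $p$, replace it by a fresh $\Delta_+$, and discard the record of the selection. The cost follows from the law of large numbers. ∎

### C. Noise Removal by a Reflection

Let $B'$ be a qubit held by Bob, and put $\xi=\omega\otimes|0\rangle\langle0|_{B'}$.

*Lemma 2:* There is a projector $\Pi$ on $ABB'$ such that $U=\mathbb 1-2\Pi$ satisfies

$$\langle0|U\xi U|0\rangle_{B'}=(1-p)\rho,\qquad\operatorname{tr}\Pi\xi\le p/2. \tag{7}$$

*Proof:* Put $\rho'=(1-p)\rho$, so that $\rho'\le\omega$ by (6). With inverses taken on the support of $\omega$, define

$$F=\omega^{-1/2}\big(\omega^{1/2}\rho'\omega^{1/2}\big)^{1/2}\omega^{-1/2}. \tag{8}$$

Then $F\omega F=\rho'$. Since $\omega^{1/2}\rho'\omega^{1/2}\le\omega^2$ and the square root is operator monotone, $0\le F\le\mathbb 1$. In the standard basis of $B'$, let

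$$U=\begin{pmatrix}F&\sqrt{\mathbb 1-F^2}\\ \sqrt{\mathbb 1-F^2}&-F\end{pmatrix}. \tag{9}$$

This operator is Hermitian and squares to $\mathbb 1$, so $\Pi=(\mathbb 1-U)/2$ is a projector. The first claim is $F\omega F=\rho'$. The second follows from

$$\operatorname{tr}U\xi=\operatorname{tr}F\omega\ge\operatorname{tr}F^2\omega=1-p. \tag{10}$$

∎

### D. Applying the Reflection

Sending $A$ to Bob and back would cost $2\log d$. We instead send it many times, each time with a small amplitude.

*Lemma 3:* Let $\Pi$ be a projector and $\xi$ a state on $ABB'$ with $\operatorname{tr}\Pi\xi\le\varepsilon/2$. Put $U=\mathbb 1-2\Pi$ and $r=\lceil\pi/\sqrt\varepsilon\rceil$. Then $\xi\xrightarrow{c}U\xi U$ with

$$c=2r\Big(h(\varepsilon/2)+\frac\varepsilon2\log d\Big). \tag{11}$$

*Proof:* We first give an exact protocol for one copy that uses quantum messages.

Alice holds a control qubit $G$. Let $C$ and $C'$ be copies of the space $\mathbb C|\mathrm{vac}\rangle\oplus A$. In a *query*, she applies the isometry

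$$|0\rangle_G|a\rangle_A\mapsto|a\rangle_{C'}|\mathrm{vac}\rangle_C,\qquad|1\rangle_G|a\rangle_A\mapsto|\mathrm{vac}\rangle_{C'}|a\rangle_C \tag{12}$$

and sends $C$ to Bob. He applies the identity on $|\mathrm{vac}\rangle\otimes BB'$ and $U$ on $A\otimes BB'$, and returns $C$. The state is still in the range of (12), which Alice inverts. A query thus applies $U$ controlled on $G$.

Write $|\psi_\alpha\rangle=\cos\alpha|0\rangle+\sin\alpha|1\rangle$ and put $\varphi=\pi/(2r)$. Alice prepares $G$ in $|\psi_\varphi\rangle$. The parties make $r$ queries, and after each one Alice applies $2|\psi_\varphi\rangle\langle\psi_\varphi|-\mathbb 1$ to $G$. All these steps commute with $\Pi$, so there are two cases.

- On the kernel of $\Pi$, a query does nothing, and $G$ stays in $|\psi_\varphi\rangle$.
- On the range of $\Pi$, a query maps $|\psi_\alpha\rangle$ to $|\psi_{-\alpha}\rangle$, and Alice's reflection maps this to $|\psi_{\alpha+2\varphi}\rangle$. After $r$ rounds, $G$ is in $|\psi_{\varphi+\pi}\rangle=-|\psi_\varphi\rangle$.

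The protocol therefore applies $U$ exactly and leaves $G$ in a product state with the rest.

Let $\lambda=\operatorname{tr}\Pi\xi$. In query $t=0,\dots,r-1$, and in either direction, $C$ is orthogonal to $|\mathrm{vac}\rangle$ with probability

$$p_t=(1-\lambda)\sin^2\varphi+\lambda\sin^2\big((2t+1)\varphi\big). \tag{13}$$

Since $r\ge2$, we have $\sum_t\sin^2((2t+1)\varphi)=r/2$. Hence

$$\frac1r\sum_tp_t\le\varphi^2+\frac\lambda2\le\frac\varepsilon2. \tag{14}$$

Dephasing between $|\mathrm{vac}\rangle$ and its complement cannot lower the entropy, so $S(C)\le h(p_t)+p_t\log d$. By concavity and (14), the entropies of the $2r$ messages sum to at most (11).

Now run the protocol on $n$ copies in parallel. In the exact execution, the state before each transmission is a tensor power. Replace each of the $2r$ transmissions by Schumacher compression and teleportation. The errors add, and their number does not depend on $n$. This proves the lemma. ∎

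*Proof of Theorem 1:* Apply Lemma 1, and then Lemma 3 with the projector of Lemma 2. Bob measures each $B'$. By (7), outcome 0 has probability $1-p$ and leaves exactly $\rho$. Each copy with outcome 1 is replaced by a fresh $\rho$, which costs $p\log d$ per original copy. The total cost is at most

$$2\varepsilon\log d+r\varepsilon\log\frac{2ed}{\varepsilon}\le(\pi\sqrt\varepsilon+3\varepsilon)\log\frac{2ed}{\varepsilon}\le g(\varepsilon,d). \tag{15}$$

∎

### E. Repaying the Ebits

The next lemma is a standard recycling argument. We include it because it must also cover sources not known in advance to be distillable.

*Lemma 4:* If $\sigma\xrightarrow{c}\rho$, then $E_D(\sigma)\ge E_D(\rho)-c$.

*Proof:* See Appendix A. ∎

Theorem 2 follows from Theorem 1 and Lemma 4, applied in both directions.

For Corollary 1, abbreviate $g=g(\varepsilon,d)$. The parties can distill the ebits required by Theorem 1 from additional copies of $\sigma$, at an asymptotic overhead of $g/E_D(\sigma)$ copies per converted copy. Thus

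$$K_D(\rho)\le\Big(1+\frac{g}{E_D(\sigma)}\Big)K_D(\sigma). \tag{16}$$

Together with $K_D\le\log d$ and symmetry, this gives (4). By Theorem 2, the denominator of (4) stays bounded away from zero near a distillable state.

*Remark 2:* The same proof gives (3) for distillation by any class of operations that contains LOCC and is closed under composition and tensor products. Separable operations are an example. □

## V. THE DISTILLABLE KEY

We now prove Theorem 3. Sections V-A and V-B construct the lock and bound what can be extracted without opening it. Section V-C builds the source. Sections V-D and V-E give the achievable rate and the converse.

We write $\Omega$ for the maximally mixed state of whichever systems are in question, and $\Gamma$ for the transpose on all of Bob's systems. A state on "$a+a$ qubits" has $a$ qubits per party.

### A. Codebook Construction

By [4], there is a state $\beta$ with $\beta^\Gamma\ge0$ and $K_D(\beta)>0$. Embed it in $m_0+m_0$ qubits and put $\kappa=K_D(\beta)/m_0$. Fix a negative integer power $\tau$ of 2 with $\tau\le\min\{1/32,\kappa/672\}$, and define the constants

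$$\gamma=\tau^3/5,\qquad J=2^{10}\tau^{-4},\qquad L=J\log J. \tag{17}$$

The growing parameter is an integer $m$. Put

$$q=16^m,\qquad D=q^L,\qquad b=\log D=4mL. \tag{18}$$

We use $J$ codebooks. Each is an orthonormal basis of $\mathbb C^D$ labeled by $x\in\mathbb F_q^L$. They must hide $x$ from every observation made without the codebook index.

*Lemma 5:* There are $J$ orthonormal bases of $\mathbb C^D$, with rank-one projectors $e_{\theta,x}$, such that every state $\varrho$ satisfies

$$\frac1J\sum_{\theta=1}^JH\big((\operatorname{tr}\varrho\,e_{\theta,x})_x\big)\ge\Big(1-\frac{50}J\Big)b. \tag{19}$$

*Proof:* See Appendix B. ∎

The transposed projectors also satisfy (19). Below, $e$ and $e'$ are any two families with this property.

Index the $q$ Hermitian Pauli operators on $m+m$ qubits as $W_z$, $z\in\mathbb F_q$, by identifying the additive group of $\mathbb F_q$ with $\mathbb F_2^{4m}$. For a *payload* state $\eta$ on $m+m$ qubits, put $\eta_{1,z}=W_z\eta W_z$ and $\eta_{0,z}=\Omega$. Define

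$$\mathcal L_{\theta,t}(\eta)=\frac1{D^2}\sum_{x,y\in\mathbb F_q^L}\eta_{t,\,x\cdot y}\otimes e_{\theta,x}\otimes e'_{\theta,y},\qquad\mathcal L(\eta)=\frac1{2J}\sum_{\theta,t}\mathcal L_{\theta,t}(\eta). \tag{20}$$

Alice holds the codeword $e_{\theta,x}$ and Bob holds $e'_{\theta,y}$. A copy with $t=1$ is *real*: its payload is encrypted by the inner product $x\cdot y$. A copy with $t=0$ carries artificial noise instead. We call $(\theta,t)$ the *label*.

### B. Converse for the Lock

A *product measurement* is a finite POVM with effects $M_\ell=M^A_\ell\otimes M^B_\ell$.

*Lemma 6:* The following holds for all $n$ above a threshold depending only on $\tau$. Let $\eta$ be any payload, and let $\xi$ be any state on $a+a$ qubits with $a\le\tau mn$. Let $P$ and $Q$ be the outcome distributions of a product measurement on $\mathcal L(\eta)^{\otimes n}\otimes\xi$ and on $\Omega$, respectively. Then there is a function $0\le P'\le P$ with

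$$\sum_\ell P'(\ell)\ge\frac23,\qquad P'\le2^{21\tau mn}Q. \tag{21}$$

The proof has three steps:

1) We define a set $I$ of copies whose codewords the outcome has exposed, and show that few noise copies belong to $I$.
2) We show that outside $I$, noise copies cannot greatly outnumber real ones. Hence $I$ is small.
3) We bound the likelihood ratio on the event that $I$ is small.

Let $\Theta,X,Y$ be the length-$n$ sequences of hidden variables in (20), and let $R\subseteq[n]$ be the set of real copies. They are independent and uniform. Discard zero effects. For fixed $(\ell,\theta)$, define the probability distributions

$$\mu(x)=\frac{\operatorname{tr}M^A_\ell(\mathbb 1\otimes e_{\theta,x})}{\operatorname{tr}M^A_\ell},\qquad\nu(y)=\frac{\operatorname{tr}M^B_\ell(\mathbb 1\otimes e'_{\theta,y})}{\operatorname{tr}M^B_\ell}, \tag{22}$$

where $e_{\theta,x}=\bigotimes_ie_{\theta_i,x_i}$. We write $\mu(x_S)$ for the marginal on $S\subseteq[n]$, with $\mu(x_\emptyset)=1$.

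Fix a nontrivial additive character $\chi$ of $\mathbb F_q$. The Pauli operators can be relabeled as $V_u$, $u\in\mathbb F_q$, so that $W_zV_uW_z=\chi(uz)V_u$ and $V_0=\mathbb 1$. Then

$$\eta_{1,z}=4^{-m}\sum_u\chi(uz)\operatorname{tr}(\eta V_u)\,V_u, \tag{23}$$

and $\eta_{0,z}$ is the term $u=0$. Expand $\xi$ in the same way over its $16^a$ Pauli operators, indexed by $v$. Every Pauli operator is a product across the two parties, with each factor between $-\mathbb 1$ and $\mathbb 1$. Every Pauli expectation has modulus at most 1. Therefore

$$\Pr(\ell,x,y\mid\theta,R)=Q(\ell)\sum_{u\in\mathbb F_q^n:\ \operatorname{supp}u\subseteq R}\ \sum_v\chi_u(x,y)\,\alpha_{u,v}(x)\,\alpha'_{u,v}(y), \tag{24}$$

where $\chi_u(x,y)=\prod_i\chi(u_i\,x_i\cdot y_i)$. The functions $\alpha,\alpha'$ are obtained from (22) by replacing $\mathbb 1$ with the local Pauli factor and absorbing the Pauli expectations. They depend on $(\ell,\theta)$ but not on $R$, and

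$$|\alpha_{u,v}|\le\mu,\qquad|\alpha'_{u,v}|\le\nu. \tag{25}$$

With ties broken in a fixed order, define

$$I_A(x)=\arg\max_{S\subseteq[n]}\ \mu(x_S)\,D^{(1-\gamma)|S|}. \tag{26}$$

Define $I_B(y)$ from $\nu$ in the same way. Put $\mathbf I=(I_A,I_B)$ and $I=I_A\cup I_B$. For fixed $(\ell,\theta)$, each of the at most $4^n$ values of $\mathbf I$ determines a rectangle $\mathcal X\times\mathcal Y$ of pairs $(x,y)$. Let

$$c_{\mathbf I}(u,v)=\sum_{x\in\mathcal X,\,y\in\mathcal Y}\chi_u(x,y)\,\alpha_{u,v}(x)\,\alpha'_{u,v}(y). \tag{27}$$

Summing (24) over the rectangle gives

$$\Pr(\ell,\mathbf I\mid\theta,R)=Q(\ell)\,\Lambda_{\mathbf I}(R),\qquad\Lambda_{\mathbf I}(R)=\sum_{\operatorname{supp}u\subseteq R}\ \sum_vc_{\mathbf I}(u,v). \tag{28}$$

Call $u$ *high* for $\mathbf I$ if $|\operatorname{supp}u\setminus I|>\tau^3n$, and *low* otherwise. Put $s_i=1$ for $i\in R$ and $s_i=-1$ otherwise.

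*Lemma 7:* For every $(\ell,\theta,\mathbf I)$, we have $\sum_{u\text{ high}}\sum_v|c_{\mathbf I}(u,v)|\le16^{-n}$.

*Proof:* See Appendix C. ∎

*Lemma 8:* $\mathrm E|I\setminus R|\le0.26\,\tau n$.

*Proof:* See Appendix D. ∎

*Lemma 9:* $\Pr\big(\sum_{i\notin I}s_i\le-\tau n\big)\le e^{-0.14\tau^2n}+2^{-n}$.

*Proof:* See Appendix E. ∎

*Proof of Lemma 6:* We have the identity

$$|I|=\sum_{i=1}^ns_i-\sum_{i\notin I}s_i+2|I\setminus R|. \tag{30}$$

By Hoeffding's inequality and Lemma 9, the first two terms total at most $2\tau n$ with probability $1-o(1)$. By Lemma 8 and Markov's inequality, $|I\setminus R|\le\tau n$ with probability at least $0.74$. Hence

$$P'(\ell):=\Pr(\ell,\ |I|\le4\tau n) \tag{31}$$

has total mass at least $2/3$ for large $n$.

If $|I|\le4\tau n$, the number of pairs $(u,v)$ with $u$ low is at most $16^aq^{(4\tau+\tau^3)n}2^{h(\tau^3)n}$. By (25), $|c_{\mathbf I}(u,v)|\le\mu(\mathcal X)\nu(\mathcal Y)$, and these bounds sum to 1 over $\mathbf I$. By Lemma 7, the high terms contribute at most $4^n16^{-n}\le1$ in total. Averaging (28) over $\theta$ and $R$, we get

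$$\frac{P'(\ell)}{Q(\ell)}\le2^{(20\tau+4\tau^3)mn+h(\tau^3)n}+1. \tag{32}$$

For $\tau\le1/32$,

$$h(\tau^3)\ln2\le\tau^3\big(1+3\ln(1/\tau)\big)\le0.36\,\tau^2. \tag{33}$$

So (32) is at most $2^{21\tau mn}$ for large $n$. ∎

*Remark 3:* Lemma 5 applies directly only to noise copies, where no other system is correlated with a codeword. Lemma 9 transfers its conclusion to the real copies. This is the purpose of the artificial noise in (20). □

### C. The Source

We attach the label to the lock in hidden form. Put $\delta=\tau/(20L)$, and fix a power of two $k\ge2J/\delta$. Let $\Sigma$ be the normalized projector onto the symmetric subspace of $\mathbb C^k\otimes\mathbb C^k$. Then

$$\Sigma^\Gamma=\frac k{k+1}\,\Omega+\frac1{k+1}\,\Phi_k. \tag{34}$$

The parties share one such pair of systems for each of the $2J$ labels. In the state $\zeta_{\theta,t}$, the pair indexed by $(\theta,t)$ is in $\Omega$ and all other pairs are in $\Sigma$. This takes $a_0=2J\log k$ qubits per party, which does not depend on $m$. By (34),

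$$\zeta_{\theta,t}^\Gamma\ge(1-2J/k)\,\Omega\ge(1-\delta)\,\Omega. \tag{35}$$

Let $m\ge a_0$ be a multiple of $m_0$, and put $\beta_m=\beta^{\otimes m/m_0}$. Then $\beta_m^\Gamma\ge0$ and $K_D(\beta_m)\ge\kappa m$. With $e'=e$, define

$$\sigma_0=\frac1{2J}\sum_{\theta,t}\mathcal L_{\theta,t}(\beta_m)\otimes\zeta_{\theta,t}. \tag{36}$$

This state has $N_0=m+b+a_0$ qubits per party. Add one flag qubit per party, so that $N=N_0+1\le5Lm$. With $\varepsilon=a_0/N_0\le1/2$, put

$$\sigma=\sigma_0\otimes|00\rangle\langle00|,\qquad\rho=(1-\varepsilon)\sigma+\varepsilon\,\Phi_2^{\otimes N_0}\otimes|11\rangle\langle11|. \tag{37}$$

The distance between these states is $\varepsilon\le2a_0/N$.

### D. Achievable Rate

Given copies of $\rho$, the parties read their flags. Asymptotically they obtain $\varepsilon N_0=a_0$ ebits and $1-\varepsilon$ copies of $\sigma_0$ per copy of $\rho$. This is enough for Alice to teleport her half of $\zeta$ in every copy of $\sigma_0$.

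Bob tests each of the $2J$ pairs for antisymmetry. Only the pair indexed by the true label can be antisymmetric, and it is so with probability $(k-1)/(2k)\ge1/4$. With probability at least $1/8$, he therefore learns $\theta$ and finds that the copy is real.

In that case both parties measure their codewords in basis $\theta$, announce $x$ and $y$, and undo $W_{x\cdot y}$ locally. They are left with exactly $\beta_m$. Hence

$$K_D(\rho)\ge\frac{(1-\varepsilon)\kappa m}8\ge\frac{\kappa m}{16}. \tag{38}$$

### E. Converse for Theorem 3

Consider a key distillation protocol on $\sigma_0^{\otimes n}$. Its outcome $\ell=(z,k_A,k_B)$ has an effect of the form $M^A_{z,k_A}\otimes M^B_{z,k_B}$. Let $P$ be the outcome distribution, and let $Q$ be the outcome distribution on $\Omega$. Under $Q$, the two keys are independent given the transcript.

Transposing Bob's effects gives another product measurement. It has distribution $P$ on $(\sigma_0^\Gamma)^{\otimes n}$ and distribution $Q$ on $\Omega$. Partial transposition commutes with conjugation by Pauli operators. So (35) and $\beta_m^\Gamma\ge0$ give

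$$\sigma_0^\Gamma=(1-\delta)\,\mathcal L(\beta_m^\Gamma)\otimes\Omega+\delta\sigma' \tag{39}$$

for some state $\sigma'$, where Bob's codebooks in $\mathcal L$ are now the transposed ones.

Expand the $n$th tensor power of (39), and let $O$ be the random set of copies in the state $\sigma'$. With probability $1-o(1)$, we have $|O|\le2\delta n$. For such $O$, there are $n'\ge n/2$ other copies, and

$$|O|N_0\le10\,\delta Lmn=\tau mn/2\le\tau mn'. \tag{40}$$

Absorb the factors $\Omega$ of (39) into the local effects, which leaves $Q$ unchanged. Apply Lemma 6 to the $n'$ copies, with $\xi=\sigma'^{\otimes|O|}$, and average over $O$. For large $n$, we obtain $0\le P'\le P$ with mass at least $1/2$ and $P'\le2^{21\tau mn}Q$.

By the definition of key distillation, $P$ is within distance $o(1)$ of a distribution

$$P^*(z,k_A,k_B)=P^*(z)\,\frac{1\{k_A=k_B\}}{|\mathcal K|}. \tag{41}$$

Conditional independence under $Q$ and two uses of the Cauchy–Schwarz inequality give $\sum_\ell\sqrt{P^*Q}\le|\mathcal K|^{-1/2}$. In the other direction,

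$$\sum_\ell\sqrt{P^*Q}\ge2^{-21\tau mn/2}\sum_\ell\min\{P^*,P'\}\ge2^{-21\tau mn/2}\Big(\frac12-o(1)\Big). \tag{42}$$

Thus $\log|\mathcal K|\le21\tau mn+O(1)$, and

$$K_D(\sigma)=K_D(\sigma_0)\le21\tau m\le\frac{\kappa m}{32}. \tag{43}$$

Combining (38) and (43) proves Theorem 3 with $c=\kappa/(160L)$ and $C=2a_0$. ∎

## VI. DISCUSSION

### A. Why the Two Rates Differ

By Theorem 1, a small perturbation is never worth more than a small supply of ebits. Entanglement distillation can repay that supply from its own output. Key distillation cannot, because its output is classical. It is known that borrowed *key* gives no net advantage [16]. The state (36) shows that a constant number of borrowed *ebits* per copy can give an unbounded one.

The usual upper bounds on $K_D$ are the regularized relative entropy of entanglement and the squashed entanglement. Both are asymptotically continuous, so on $\sigma$ they are at least $K_D(\rho)-o(N)$. Neither can prove (43), which is why Lemma 6 is needed.

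### B. Comparison with Related Work

- Reference [12]: We share with it the use of artificial noise to remove the dependence on an unknown state, and follow it in the certification of a random code on a quantized continuum. There, the noise remains in the channel. In Section IV it must be removed, because an unknown protocol is to be run afterwards.

- References [10] and [11]: These use simulation by mixing, for states and for two-way assisted channel capacities respectively. Mixing gives Lemma 1. It produces $\rho$ from $\sigma$ cheaply only if $\rho\ge(1-p)\sigma$ for a small $p$, which can fail however close the states are. Lemmas 2 and 3 supply the reverse direction.

- References [7], [8] and [19]: The common state (6) is the one used in continuity bounds for entropies [7], [8]. The operator (8) appears in the study of fidelity in [19].

- References [13]–[15]: The rotation in Lemma 3 is Grover's. Distributed search is due to [14], and a single-qubit version for the AND function with small information cost is discussed in [15]. We apply the rotation to an arbitrary joint projector, where it implements the reflection exactly.

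- References [20] and [21]: Hiding a long string by a short choice of basis is the locking effect of [20]. Random bases and nets were used for it in [21], before [12]. Lemma 5 is a result of this known type, proved here for completeness.

- References [22]–[24]: Definition (26) is modeled on density restoration in lifting theorems [22]. The passage from small Fourier coefficients to low degree follows the polynomial method in communication complexity [23]. The two are combined for hybrid classical and quantum protocols in [24], where the classical communication is bounded. In Lemma 6 it is unlimited, and the size of $I$ is instead controlled through the noise copies.

- References [25]–[27]: Hiding data in Werner states is due to [25]. The invariance of local measurement statistics under partial transposition was used to bound key repeaters in [26]. The last step of Section V-E is a form of the conditional independence converse of [27].

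## VII. CONCLUSION

We have shown that nearby bipartite states are interconvertible at a small entanglement cost. It follows that the distillable entanglement is continuous everywhere and asymptotically continuous. The distillable key is continuous at distillable states, but it is not asymptotically continuous.

We have not determined whether $\sqrt\varepsilon$ in (3) can be replaced by $\varepsilon$. Theorem 3 uses growing dimension, so it does not decide whether $K_D$ is continuous at undistillable states in a fixed dimension. Channels used adaptively are also not treated here.

## APPENDIX A
## PROOF OF LEMMA 4

We use two facts from [18]. The isotropic state with overlap $1/k$ with $\Phi_k$ is separable. A state on $\mathbb C^k\otimes\mathbb C^k$ whose overlap with $\Phi_k$ exceeds $1/k$ is distillable, and so has $E_D>0$ by hashing [2].

Assume $E_D(\rho)>c$, and choose $c<c'<r<E_D(\rho)$. Put $k_1=2^{\lceil c'n\rceil}$ and $k_2=2^{\lfloor rn\rfloor}$. Conversion followed by distillation gives LOCC maps $\mathcal D_n$ that take $\sigma^{\otimes n}\otimes\Phi_{k_1}$ to within distance $o(1)$ of $\Phi_{k_2}$.

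We first show that $E_D(\sigma)>0$. Replace $\Phi_{k_1}$ by the separable isotropic state, which dominates $\Phi_{k_1}/k_1$. The output of $\mathcal D_n$ then has overlap at least $(1-o(1))/k_1$ with $\Phi_{k_2}$. This exceeds $1/k_2$ for large $n$, so $\sigma$ is distillable.

Now fix $0<r_0<E_D(\sigma)$ and an integer $j$. Distill $\lceil c'n\rceil$ ebits from $c'n/r_0+O(1)$ copies of $\sigma$. Apply $\mathcal D_n$ to $j$ successive batches of $n$ copies, supplying each batch with ebits from the preceding step. The $j+1$ errors add and vanish as $n\to\infty$. The rate is at least

$$\frac{j(r-c')}{j+c'/r_0}. \tag{44}$$

Let $j\to\infty$, and then $r\to E_D(\rho)$ and $c'\to c$. ∎

## APPENDIX B
## PROOF OF LEMMA 5

Choose the $J$ bases independently from the Haar measure. Put $w=D/J^2$, which is an integer. For $\psi\in\mathbb C^D$, define a norm by

$$\|\psi\|_*^2=\sum_\theta\ \max_{|S|=w}\ \sum_{x\in S}\langle\psi|e_{\theta,x}|\psi\rangle. \tag{45}$$

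Fix a unit vector $\psi$ and sets $S_1,\dots,S_J$ of size $w$. The inner sums $B_\theta$ are independent $\mathrm{Beta}(w,D-w)$ variables. Their moments satisfy

$$\mathrm EB_\theta^j\le\frac{w(w+1)\cdots(w+j-1)}{D^j}.$$

Hence $\mathrm Ee^{DB_\theta/2}\le2^w$, and $\Pr(\sum_\theta B_\theta>12)\le2^{wJ}e^{-6D}$. There are at most $(eJ^2)^{wJ}$ choices of the sets. Since $\ln(2eJ^2)\le2J$,

$$\Pr\big(\|\psi\|_*^2>12\big)\le(2eJ^2)^{D/J}e^{-6D}\le e^{-4D}. \tag{46}$$

Quantize the unit sphere by a $1/2$-net with at most $25^D$ points. As $25e^{-4}<1$, some choice of bases has $\|\psi\|_*^2\le12$ on the whole net. For this choice, the supremum $\mathsf s$ of $\|\cdot\|_*$ on the sphere satisfies $\mathsf s\le\sqrt{12}+\mathsf s/2$. Thus $\mathsf s^2\le48$.

So for every pure state, the $w$ likeliest outcomes carry mass at most $48/J$ on average over $\theta$. Every other outcome has probability at most $1/w$. The average entropy is therefore at least

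$$\Big(1-\frac{48}J\Big)(b-2\log J)\ge\Big(1-\frac{50}J\Big)b, \tag{47}$$

because $b\ge J\log J$. Concavity of entropy extends the bound to mixed states. ∎

## APPENDIX C
## PROOF OF LEMMA 7

Compare $I_A$ with $[n]$ in (26). For $x\in\mathcal X$, this gives

$$\mu(x)\le D^{\gamma n}\tilde\mu(x),\qquad\tilde\mu(x):=\mu(x_{I_A})\,D^{-(n-|I_A|)}. \tag{48}$$

Here $\tilde\mu$ is a probability distribution under which the coordinates outside $I_A$ are uniform and independent of all others. The same holds for $\nu$. By (25), there are functions $f,f'$ bounded in modulus by 1 such that

$$c_{\mathbf I}(u,v)=D^{2\gamma n}\ \mathrm E_{\tilde\mu\times\tilde\nu}\big[\chi_u(x,y)f(x)f'(y)\big]. \tag{49}$$

Let $S=\operatorname{supp}u\setminus I$, and condition on all coordinates of $x$ and $y$ outside $S$. Then $x_S$ and $y_S$ are independent and uniform. As a function of them, $\chi_u$ is a $D^{|S|}\times D^{|S|}$ sign matrix. Its rows are orthogonal because $u_i\ne0$ on $S$, so its operator norm is $D^{|S|/2}$. The conditional expectation in (49) thus has modulus at most $D^{-|S|/2}$.

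If $u$ is high, then $|S|>5\gamma n$. Since $L\gamma\ge6$,

$$|c_{\mathbf I}(u,v)|\le D^{-\gamma n/2}=q^{-L\gamma n/2}\le q^{-3n}. \tag{50}$$

There are $q^n16^a\le q^{2n}$ pairs $(u,v)$, and $q\ge16$. ∎

## APPENDIX D
## PROOF OF LEMMA 8

We bound $H^*=H(X_{R^c}\mid\ell,\Theta,R,X_R)$ from both sides.

Fix $R$ and $i\notin R$, and condition on $\Theta_j,X_j$ for all $j\ne i$. The payload of copy $i$ is $\Omega$. So is Bob's $i$th codeword, after averaging over $Y_i$. Hence the state of all systems other than Alice's $i$th codeword does not depend on $(\Theta_i,X_i)$.

The outcome $\ell$ is therefore produced by a POVM $\{E_\ell\}$ on that codeword, and this POVM does not depend on $(\Theta_i,X_i)$. Given $\ell$, the index $\Theta_i$ is still uniform. Given also $\Theta_i=\theta$, the law of $X_i$ is $\operatorname{tr}(E_\ell e_{\theta,x})/\operatorname{tr}E_\ell$. By Lemma 5, the entropy of $X_i$ given $\ell$, $\Theta$ and all other $X_j$ is at least $(1-50/J)b$. The chain rule and $\mathrm E|R^c|=n/2$ give

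$$H^*\ge\frac{nb}2-\frac{25nb}J. \tag{51}$$

For the upper bound, put $S=I_A\setminus R$ and compare $I_A$ with $I_A\cap R$ in (26). The maximum in (26) is positive, so

$$\mu(x_S\mid x_{I_A\cap R})\ge D^{-(1-\gamma)|S|}. \tag{52}$$

Given $(\ell,\Theta,R,X_R)$ and $I_A$, the string $X_S$ thus has at most $D^{(1-\gamma)|S|}$ possible values. The set $I_A$ has entropy at most $n$, and each remaining coordinate has entropy at most $b$. Hence

$$H^*\le n+\frac{nb}2-\gamma b\,\mathrm E|I_A\setminus R|. \tag{53}$$

Since $b\ge J$, (51) and (53) give $\mathrm E|I_A\setminus R|\le26n/(\gamma J)$. The same bound holds for $I_B$. Finally, $52/(\gamma J)=260\tau/1024<0.26\tau$. ∎

## APPENDIX E
## PROOF OF LEMMA 9

Fix $(\ell,\theta,\mathbf I)$, and view $\Lambda_{\mathbf I}$ in (28) as a function of $s\in\{\pm1\}^n$. Let $\hat\Lambda(S)=\mathrm E_s[\Lambda_{\mathbf I}(s)\prod_{i\in S}s_i]$ for uniform $s$. Since $\Lambda_{\mathbf I}\ge0$, we have $|\hat\Lambda(S)|\le\hat\Lambda(\emptyset)$.

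The indicator of $\operatorname{supp}u\subseteq R$ equals $\prod_{i\in\operatorname{supp}u}(1+s_i)/2$. Therefore

$$\hat\Lambda(S)=\sum_{\operatorname{supp}u\supseteq S}\ \sum_v2^{-|\operatorname{supp}u|}c_{\mathbf I}(u,v). \tag{54}$$

If $S$ is disjoint from $I$ and $|S|>\tau^3n$, every $u$ in this sum is high. Lemma 7 then gives $|\hat\Lambda(S)|\le16^{-n}$.

Averaging $\Lambda_{\mathbf I}$ over $s_I$ removes all coefficients whose set meets $I$. For every value of $s_{I^c}$, this average is consequently at most

$$2^{h(\tau^3)n}\hat\Lambda(\emptyset)+8^{-n}. \tag{55}$$

For fixed $\mathbf I$, the event $\sum_{i\notin I}s_i\le-\tau n$ depends only on $s_{I^c}$. By Hoeffding's inequality, its uniform measure is at most $e^{-\tau^2n/2}$. Also, by (28),

$$\sum_{\ell,\theta,\mathbf I}J^{-n}Q(\ell)\,\hat\Lambda(\emptyset)=1. \tag{56}$$

Sum (55) over $(\ell,\theta,\mathbf I)$ with the weights $J^{-n}Q(\ell)$. The probability of the event is then at most

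$$2^{h(\tau^3)n}e^{-\tau^2n/2}+4^n8^{-n}. \tag{57}$$

By (33), this is at most $e^{-0.14\tau^2n}+2^{-n}$. ∎
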